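\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\Gk}{\Gamma_k^+}
\newcommand{\Gkc}{\overline{\Gamma_k^+}}
\newcommand{\uin}{u_{\rm in}}
\newcommand{\uout}{u_{\rm out}}

\begin{document}

\title[The singular $\sigma_k$-Yamabe equation]{Sharp dimension thresholds for the singular $\sigma_k$-Yamabe equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all integers $2\le k<n/2$, we determine how large the singular set of a
complete conformal metric of constant positive $\sigma_k$-curvature on
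$\Sp^n$ can be. On any closed admissible manifold, we prescribe as singular
set an arbitrary closed submanifold of dimension $1\le p\le p_k(n)$, where
$p_k(n)$ is the threshold of the model $\mathbb H^{p+1}\times\Sp^{n-p-1}$. On
the sphere the condition $p\le p_k(n)$ is known to be necessary, but general
submanifolds had been realized only for $k=2$ and $p<p_2(n)$. Nonsmooth sets
obey a larger threshold: every number in $(0,(n-2k)/2)$ occurs as a Hausdorff
dimension, so the upper bound of Gonz\'alez is sharp. Both constructions pass
through regions where ellipticity degenerates. We cross them with factors of
Schwarzschild type and measure errors against the local Newton scale.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix integers $2\le k<n/2$ and a closed connected Riemannian manifold
$(M^n,g)$. Its Schouten tensor is
\[
 A_g=\frac1{n-2}\Big(\operatorname{Ric}_g-\frac{R_g}{2(n-1)}g\Big).
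\]
We write $\sigma_j$ for the $j$-th elementary symmetric function of the
eigenvalues, and call $g$ \emph{admissible} if $g^{-1}A_g$ lies in
$\Gk=\{\sigma_1>0,\dots,\sigma_k>0\}$. Given a compact set $\Sigma\subset M$,
the singular $\sigma_k$-Yamabe problem is to find a complete metric
$\tilde g$ on $M\setminus\Sigma$, conformal to $g$, such that
\begin{equation}\label{eq:main}
 \sigma_k(\tilde g^{-1}A_{\tilde g})=1,\qquad
 \tilde g^{-1}A_{\tilde g}\in\Gk .
\end{equation}
The basic question is how large $\Sigma$ can be.

For the scalar curvature, one number gives the answer. Schoen and Yau
\cite{SY} proved that $\dim_H\Sigma\le(n-2)/2$ on the sphere, and Mazzeo and
Pacard \cite{MP} realized every closed submanifold of dimension
$1\le p\le(n-2)/2$. For $k\ge2$ there are two candidates. Chang, Hang and Yang
\cite{CHY} for $k=2$, and Gonz\'alez \cite{Gon} for all $k$, proved that a
complete solution on $\Sp^n\setminus\Sigma$ forces
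\begin{equation}\label{eq:gonzalez}
 \dim_H\Sigma\le\frac{n-2k}2 .
\end{equation}
The second candidate comes from $\mathbb H^{p+1}\times\Sp^{n-p-1}$, which is
conformal to $\Sp^n\setminus\Sp^p$. Let $d_{k,n}$ be the largest zero, as a
polynomial in $d$, of the coefficient of $s^k$ in
$(1+s)^{(n+d)/2}(1-s)^{(n-d)/2}$, and put
\[
 p_k(n)=\frac{n-2-d_{k,n}}2 .
\]
For instance, $p_2(n)=(n-2-\sqrt n)/2$ and $p_3(n)=(n-2-\sqrt{3n-2})/2$. Write
$x^{[j]}$ for an entry repeated $j$ times. By \cite[Lemma 2.1]{LLM}, an
integer $p\ge0$ satisfies $p\le p_k(n)$ if and only if
\begin{equation}\label{eq:modelcone}
 \big((-1)^{[p+1]},1^{[n-p-1]}\big)\in\Gkc ,
\end{equation}
and $p<p_k(n)$ if and only if this vector is in $\Gk$. One always has
$p_k(n)<(n-2k)/2$; see Appendix~\ref{app}.

For $k=2$, Gonz\'alez and Mazzieri \cite{GM} constructed the radial models,
and Espinal and Gonz\'alez \cite{EG} used them to realize submanifolds of
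dimension $0<p<p_2(n)$. They conjectured that $p<p_k(n)$ is necessary for all
$k$. Li, Liu and Ma \cite{LLM} recently proved that a smooth singular
submanifold of $\Sp^n$ satisfies $p\le p_k(n)$. They also showed that equality
can occur when $k=2$ and $\Sigma$ is an equatorial sphere. For isolated
singularities we refer to \cite{MS}. To our knowledge, two questions have
remained open: whether all submanifolds with $1\le p\le p_k(n)$ occur, and
whether \eqref{eq:gonzalez} can be improved for general compact sets.

The obstacle in both questions is degenerate ellipticity. Let $r$ be the
distance to a $p$-dimensional submanifold, let $t=-\log r$, and consider a
metric $e^{2u(t)}r^{-2}g$ with slope $z=u'$. The background has slope $-1$ and
the product model has slope $0$. Up to a positive factor, the Schouten
endomorphism is
\[
 (\text{flat model term})+r^2g^{-1}A_g+O(r|1+z|).
\]
For constant $z$, the model term and its Newton tensor vanish at $z=-1$, and
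the model term leaves the cone at a slope $z_*\ge0$. When $p<p_k(n)$, this is
exactly the far-field slope of the radial solution. The room inside the cone
is of order $(1+z)(z_*-z)$, so the relative size of the error is
\[
 \Xi=\frac r{|z_*-z|}.
\]
A small tube does not by itself make $\Xi$ small. Deng, Lu and Wei \cite{DLW}
faced the same phenomenon when constructing blow-up for the compact
$\sigma_2$-Yamabe equation. They matched a bubble to a Schwarzschild factor,
and they required errors to be small relative to the Newton scale of that
profile. We take this idea from their paper and use it to answer both
questions.

\begin{theorem}[Prescribed singular submanifolds]\label{thm:smooth}
Assume that $(M^n,g)$ is admissible. Let $\Sigma\subset M$ be a nonempty
closed embedded submanifold, each component of which has a dimension $p$ with
$1\le p\le p_k(n)$. Then $M\setminus\Sigma$ carries a smooth conformal metric
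$\tilde g$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\tilde g$ is complete and solves \eqref{eq:main};
\item near a component with $p<p_k(n)$, it is comparable to $r^{-2}g$;
\item near a component with $p=p_k(n)$, it is comparable to
$r^{-2}|\log r|^{-1/k}g$.
\end{enumerate}
\end{theorem}

We assume neither local conformal flatness nor the existence of a background
solution. Combining this with \cite[Theorem 1.1]{LLM} gives a full
characterization on the sphere.

\begin{corollary}
A closed embedded submanifold $\Sigma^p\subset\Sp^n$ with $p\ge1$ is the
singular set of a complete conformal solution of \eqref{eq:main} if and only
if $p\le p_k(n)$.
\end{corollary}

\begin{theorem}[Sharpness of the Hausdorff bound]\label{thm:fractal}
For every $d\in(0,(n-2k)/2)$ there is a Schottky group with limit set
$\Lambda\subset\Sp^n$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
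\item $\dim_H\Lambda=d$;
\item $\Sp^n\setminus\Lambda$ carries a complete conformal solution of
\eqref{eq:main}, which descends to the closed quotient manifold.
\end{enumerate}
\end{theorem}

Thus \eqref{eq:gonzalez} cannot be lowered, even for universal constructions
by lifting from closed manifolds, and the threshold $p_k(n)$ does not extend
to nonsmooth sets. For example, if $n=11$ and $k=2$, a three-dimensional
Cantor set occurs as a singular set, while no three-dimensional submanifold
does. We do not decide whether the value $d=(n-2k)/2$ itself occurs.

The proof of Theorem~\ref{thm:smooth} has two parts. Away from $\Sigma$ we
never invert a degenerate linear operator. Two factors of Schwarzschild type,
along which $\Xi$ is uniformly small, trap the solution of a nonlinear
Dirichlet problem. Near $\Sigma$ the equation is uniformly elliptic, but it
need not satisfy a maximum principle. There we solve for the low tangential
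frequencies of the radial mode as an initial value problem directed toward
$\Sigma$. A fixed point argument matches the two solutions.

The overall plan near $\Sigma$ follows \cite{MP,EG}: a radial model, a right
inverse, and the translation Jacobi field. Our construction of the right
inverse and our treatment of the exterior are different. Barriers of a similar
shape were used for point singularities by Li and Nguyen \cite{LN}.

Theorem~\ref{thm:fractal} uses the bubble--Schwarzschild transition directly.
Admissible connected sums go back to Guan, Lin and Wang \cite{GLW}, and
Schwarzschild necks appear in the work of Catino and Mazzieri \cite{CM}. What
matters here is their size. A neck of radius $\epsilon$ can be joined to the
round sphere within a cap of radius about $\epsilon^{(n-2k)/n}$, which for
$k=2$ is the transition scale of \cite{DLW}. Hence about $\epsilon^{-(n-2k)}$
necks fit on one sphere. Inversion in a neck contracts by about $\epsilon^2$,
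and this produces the dimension $(n-2k)/2$.

Sections~\ref{sec:bg} and~\ref{sec:radial} treat the tube and the radial
models. Section~\ref{sec:barriers} builds the barriers, and
Section~\ref{sec:linear} the right inverse. Theorem~\ref{thm:smooth} is proved
in Section~\ref{sec:match} and Theorem~\ref{thm:fractal} in
Section~\ref{sec:necks}.

\section{Background geometry}\label{sec:bg}

Until the end of Section~\ref{sec:match}, $(M,g)$ and $\Sigma$ are as in
Theorem~\ref{thm:smooth}. Let $r=\operatorname{dist}_g(\cdot,\Sigma)$, and fix
$r_0<1/2$ such that $\{r\le2r_0\}$ is a tubular neighborhood. Let $t\ge0$ be a
smooth nonincreasing function of $r$ that equals $-\log r$ for $r\le r_0$ and
vanishes for $r\ge2r_0$. Norms and derivatives refer to
\[
 \bar g=e^{2t}g .
\]
Near each component, $p$ denotes its dimension and $q=n-p-1$. Constants that
depend on $p$ are read component by component. A component is
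\emph{subcritical} if $p<p_k(n)$ and \emph{critical} if $p=p_k(n)$. We fix
$\alpha\in(0,1)$.

For functions $u$ and $h$ with $|h|<1/2$, put
\[
 \A[u]=\bar g^{-1}\Big(A_{\bar g}-\nabla^2u+du\otimes du
       -\tfrac12|du|^2\bar g\Big),\qquad
 \N_h(u)=\sigma_k(\A[u])-(1+h)e^{2ku}.
\]
We call $u$ admissible if $\A[u]\in\Gk$. A \emph{solution} is always
admissible. The metric $e^{2u}\bar g$ satisfies \eqref{eq:main} exactly when
$u$ solves $\N_0(u)=0$.

The model space is $\R^p\times(\R^{q+1}\setminus\{0\})$, with coordinates
$(y,x)$, $x=e^{-t}\theta$, and metric
\[
 g_0=|x|^{-2}(|dy|^2+|dx|^2)=dt^2+e^{2t}|dy|^2+g_{\Sp^q}.
\]
In Fermi coordinates centered at a point of $\Sigma$, we have $|x|=r$ and
$g_{ij}=\delta_{ij}+O(|y|+|x|)$, with bounded derivatives. Therefore
\begin{equation}\label{eq:fermi}
 |\nabla_{g_0}^j(\bar g-g_0)|_{g_0}\le C_j(|y|+|x|),\qquad j\ge0 .
\end{equation}

For $z\in\R$, set
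\[
 a=\tfrac12(1-z^2),\qquad b=\tfrac12(1+z)^2,\qquad
 D(z)=\big(-a,(-b)^{[p]},a^{[q]}\big).
\]
We identify a vector with a diagonal matrix in a frame ordered by the radial,
tangential and spherical directions, and write $e_1=(1,0,\dots,0)$. The
$g$-Hessian of $r$ is $r^{-1}$ times the projection onto the spherical
directions, plus $O(1)$. Applying the conformal change formula to
$e^{2(u+t)}g$, we find, for $u=u(t)$, $z=u'$ and $r\le r_0$,
\begin{equation}\label{eq:tube}
 \A[u]=D(z)-z'e_1+r^2g^{-1}A_g+O(r|1+z|).
\end{equation}
In the model space the last two terms are absent.

We use the standard properties of $\Gk$ from \cite{CNS}. It is a convex cone,
stable under the addition of nonnegative matrices. The function
$\sigma_k^{1/k}$ is concave and monotone on it, and the Maclaurin inequalities
hold. Deleting an entry from a vector in $\Gkc$ gives a vector in the closure
of $\Gamma_{k-1}^+$. The Newton tensor is the derivative of $\sigma_k$.

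\begin{lemma}[Admissible slopes]\label{lem:slopes}
There is $z_*\in[0,1)$, equal to zero exactly on the critical components,
such that $D(z)\in\Gk$ for $-1<z<z_*$ and $D(z_*)\in\partial\Gk$. For
$-1<z\le z_*$, the Newton tensor of $D(z)$ is positive definite and
$D(z)\in\Gamma_{k-1}^+$. Moreover, $E=(-1,0^{[p]},1^{[q]})$ lies in $\Gk$, and
for all $z\in\R$,
\begin{equation}\label{eq:split}
 D(z)=\frac{(1+z)^2}{(1+z_*)^2}D(z_*)+\frac{(1+z)(z_*-z)}{1+z_*}E .
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda\in\Gkc$ have no zero entry, and obtain $\mu$ by deleting one
entry. If $\sigma_{k-1}(\mu)=0$, then $\sigma_k(\mu)=\sigma_k(\lambda)\ge0$,
and the Maclaurin inequality gives $\sigma_k(\mu)=0$. This is impossible,
because a polynomial with real nonzero roots has no two consecutive zero
coefficients. So the Newton tensor of $\lambda$ is positive definite. Its
trace is $(n-k+1)\sigma_{k-1}(\lambda)$, whence $\lambda\in\Gamma_{k-1}^+$.

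For $|z|<1$ we have
\[
 D(z)/a=\big(-1,(-\tau)^{[p]},1^{[q]}\big),\qquad \tau=\frac{1+z}{1-z}.
\]
This vector is nonincreasing in $z$. It lies in $\Gkc$ at $z=0$ by
\eqref{eq:modelcone}, and outside $\Gkc$ for $z$ near $1$ because $p\ge1$. Let
$z_*$ be the last value for which it lies in $\Gkc$. By the first paragraph,
its $\sigma_k$ is strictly decreasing on $(-1,z_*]$. This gives the assertions
about $D(z)$. The vector $E$ dominates $D(z)/a$, so it lies in $\Gk$. Identity
\eqref{eq:split} is checked entry by entry.
\end{proof}

\section{Radial models}\label{sec:radial}

Put
\[
 S(z)=\sigma_{k-1}\big((-b)^{[p]},a^{[q]}\big),\qquad G(z)=\sigma_k(D(z)).
\]
By Lemma~\ref{lem:slopes}, $S>0$ on $(-1,z_*]$, $G>0$ on $(-1,z_*)$, and
$G(-1)=G(z_*)=0$. Appendix~\ref{app} proves the identity
\begin{equation}\label{eq:Gprime}
 G'(z)=-\big(p+(n-2k)z\big)S(z).
\end{equation}
In the model space, with $\xi=e^{2ku}$, the equation $\N_0(u)=0$ for $u=u(t)$
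becomes
\begin{equation}\label{eq:ode}
 S(z)z'=G(z)-\xi,\qquad \xi'=2kz\xi .
\end{equation}
Every trajectory with $-1<z<z_*$ and $\xi>0$ is admissible. Indeed, $\sigma_k$
is affine on the segment from $D(z)\in\Gk$ to $D(z)-z'e_1$ and is positive at
both ends.

\begin{lemma}[Subcritical profile]\label{lem:sub}
If $z_*>0$, then \eqref{eq:ode} has a solution $u_0$ on $\R$ with $-1<z<z_*$
such that
\begin{align*}
 &u_0=z_*t+O(e^{2kz_*t})\quad\text{with all derivatives, as }t\to-\infty,\\
 &(z,\xi)\to(0,G(0))\quad\text{as }t\to+\infty .
\end{align*}
\end{lemma}

\begin{proof}
The point $(z,\xi)=(z_*,0)$ is a saddle, with eigenvalues $-(p+(n-2k)z_*)$ and
$2kz_*$. Take the branch of its unstable manifold on which $\xi>0$. After a
translation in $t$, it has the stated expansion at $-\infty$. It starts in
$\{z<z_*\}$ and cannot reach $z=z_*$, where $z'<0$.

Define
\[
 Q(z)=\frac1{n-2k}\Big(G(z)+p\int_0^zS\Big),\qquad
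 H=e^{(n-2k)u}Q(z)-\frac1ne^{nu}.
\]
By \eqref{eq:Gprime}, $Q'=-zS$. Hence \eqref{eq:ode} gives
\[
 H'=p\,e^{(n-2k)u}\,z\int_0^zS\ge0,
\]
with equality only where $z=0$. Since $H\to0$ at $-\infty$, the function $H$
is positive and nondecreasing. In particular $Q(z)>\xi/n>0$. As $Q(-1)<0$, the
slope stays away from $-1$, and $u$ is bounded above. The positive lower bound
for $H$ on a forward half-line bounds $u$ below there.

The forward orbit therefore stays in a compact subset of
$\{-1<z\le z_*,\ \xi>0\}$. Its limit set is invariant and lies in $\{z=0\}$,
so it is the equilibrium $(0,G(0))$.
\end{proof}

\begin{lemma}[Critical profile]\label{lem:crit}
If $z_*=0$, then \eqref{eq:ode} has a decreasing solution $u_0$ on
$[1,\infty)$ with $e^{2ku_0}\asymp t^{-1}$ and $|u_0'|+|u_0''|=O(t^{-1})$.
\end{lemma}

\begin{proof}
By \eqref{eq:Gprime}, $G(z)\asymp|z|$ for small $z<0$. Consider the region
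\[
 -\varepsilon<z<0,\qquad \tfrac12G(z)<\xi<G(z).
\]
In it $z'>0$. On $\xi=G$ we have $(G-\xi)'=-2kz\xi>0$. On $\xi=G/2$ we have
\[
 (\xi-G/2)'=\tfrac14G\,\big(p+(n+2k)z\big)>0
\]
if $\varepsilon$ is small. So the region is forward invariant. Along any orbit
in it, $|z|\asymp\xi$ and $-\xi'\asymp\xi^2$, which gives $\xi\asymp t^{-1}$.
The bound for $z'$ follows from \eqref{eq:ode}.
\end{proof}

\section{Global barriers and admissibility}\label{sec:barriers}

A function $u$ is a \emph{supersolution} at a point if it is admissible there
and $\N_h(u)\ge0$. It is a \emph{strict} supersolution if the inequality is
strict. A \emph{subsolution} is a continuous function with values in
$[-\infty,\infty)$ that is $C^2$ at the interior points where it is finite and
is a strict supersolution at none of them. In this section,
$X\subset M\setminus\Sigma$ is a compact connected domain with smooth
boundary.

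We quote two results.
\begin{enumerate}
\item[(L)] \emph{Local estimates} \cite{GWloc,Chen}. Let $u\in C^4$ solve
$\N_h(u)=0$ on a ball. On a smaller ball, $|\nabla u|+|\nabla^2u|$ is bounded
in terms of $\sup u$, $\|h\|_{C^2}$ and the local geometry. By the
Evans--Krylov and Schauder theorems, bounds for $|u|$ and
$\|h\|_{C^{3,\alpha}}$ then give an interior $C^{5,\alpha}$ bound.
\item[(D)] \emph{Dirichlet problem} \cite{Guan}; see also
\cite[Section 4]{LN}. If $h$ is smooth and $\bar u$ is a smooth supersolution
on $X$, then $\N_h(u)=0$ has a smooth solution $u\le\bar u$ with $u=\bar u$ on
$\partial X$.
\end{enumerate}

\begin{lemma}[Comparison]\label{lem:comp}
Let $\underline u$ be a subsolution, $U$ a strict supersolution and $u$ a
supersolution, with $U,u\in C^0(X)\cap C^2(\operatorname{int}X)$. If
$\underline u<U$ in $X$ and $\underline u\le u$ on $\partial X$, then
$\underline u\le u$ in $X$.
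\end{lemma}

\begin{proof}
In terms of $v=e^{-u}$, the supersolution condition says that
\[
 B[v]=\bar g^{-1}\Big(vA_{\bar g}+\nabla^2v-\frac{|dv|^2}{2v}\bar g\Big)\in\Gk,
 \qquad \sigma_k^{1/k}(B[v])\ge\frac{(1+h)^{1/k}}v .
\]
The map $v\mapsto B[v]$ is concave and $1/v$ is convex. Hence
$v_s=(1-s)e^{-u}+se^{-U}$ defines a strict supersolution for $0<s\le1$.

Let $s$ be the least number in $[0,1]$ with $v_s\le e^{-\underline u}$. If
$s>0$, equality holds at some point, and this point is interior. There the
gradients agree and $\nabla^2v_s\le\nabla^2e^{-\underline u}$. So
$\underline u$ is a strict supersolution at that point, a contradiction.
\end{proof}

\begin{proposition}[The Dirichlet solution]\label{prop:dir}
Let $h\in C^{3,\alpha}(X)$, and let $\bar u\in C^2(X)$ be a strict
supersolution. There is exactly one solution $u\le\bar u$ in
$C^0(X)\cap C^2(\operatorname{int}X)$ with $u=\bar u$ on $\partial X$.

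Suppose that $\bar u_i\to\bar u$ in $C^2$ and that $h_i\to h$ uniformly with
bounded $C^{3,\alpha}$ norms. Then the corresponding solutions converge to $u$
locally uniformly in the interior.
\end{proposition}

\begin{proof}
Uniqueness follows from Lemma~\ref{lem:comp} with $U=\bar u+\varepsilon$.

Let $u_i\le\bar u_i$ be solutions for data converging as above. Since
$\sigma_1>0$, the function $e^{(n-2)u_i/2}$ is a positive supersolution for
the conformal Laplacian. This operator obeys the maximum principle on $X$,
because $e^{2\bar u}\bar g$ has positive scalar curvature. So $e^{(n-2)u_i/2}$
is bounded below by the positive solution of the linear equation with the same
boundary values.

By these two bounds and (L), a subsequence converges to a solution that is
continuous on $X$ and has boundary values $\bar u$. Applied to smooth
approximations of the data and combined with (D), this proves existence.
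Combined with uniqueness, it proves the last assertion.
\end{proof}

We next define the factors of Schwarzschild type. Let $\delta>0$ be so small
that, on every component,
\begin{equation}\label{eq:delta}
 E_\delta:=\frac E{1+z_*}-\delta e_1\in\Gk,\qquad
 \gamma:=\delta(1+z_*)\le\frac12 .
\end{equation}
Given $t_0>-\log r_0$ and $\kappa\in(0,1)$, let $\chi(t)$ be a cutoff that
vanishes for $t\le t_0$ and equals one for $t\ge t_0+1$. Set
\[
 \phi_+=\frac1\delta\log\big(\chi+\kappa^{-1}e^{-\gamma t}\big),\qquad
 \phi_-=\frac1\delta\log\big(1-e^{-\gamma(t-t_0)}\big),
\]
with $\phi_-=-\infty$ for $t\le t_0$. Since $t$ vanishes outside the tubes,
$z_*t$ and $\phi_+$ are smooth on $M\setminus\Sigma$.

\begin{lemma}[Factors of Schwarzschild type]\label{lem:schw}
If $t_0$ is large and then $\kappa$ is small, the following hold:
$\phi_-<0<\phi_+$; the function $z_*t+\phi_+$ is admissible on
$M\setminus\Sigma$; and $z_*t+\phi_-$ is admissible at no point of
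$\{t>t_0\}$.
\end{lemma}

\begin{proof}
For $t\ge t_0+1$ and $t>t_0$, respectively, the two functions have slopes
\[
 z=z_*-\frac{1+z_*}{1+\kappa e^{\gamma t}},\qquad
 z=z_*+\frac{1+z_*}{e^{\gamma(t-t_0)}-1}.
\]
Both satisfy $z>-1$ and $z'=\delta(1+z)(z_*-z)$. In both cases
$\Xi=r/|z_*-z|\le2e^{-t_0/2}$, independently of $\kappa$. By \eqref{eq:tube}
and \eqref{eq:split},
\begin{equation}\label{eq:relative}
 \A=r^2g^{-1}A_g+\frac{(1+z)^2}{(1+z_*)^2}D(z_*)
   +(1+z)(z_*-z)\big[E_\delta+O(\Xi)\big].
\end{equation}
For large $t_0$ the bracket lies in $\Gk$.

For the first function $z<z_*$, so \eqref{eq:relative} is a sum of elements of
$\Gkc$, two of which lie in $\Gk$. On the compact set $\{t\le t_0+1\}$, the
associated metric is a constant multiple of
$(1+\kappa\chi e^{\gamma t})^{2/\delta}g$. This is admissible for small
$\kappa$ because $g$ is. Small $\kappa$ also gives $\phi_+>0$.

For the second function $z>z_*\ge0$, so the term $r^2g^{-1}A_g$ can be
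absorbed in $O(\Xi)$. If $\A\in\Gk$, moving the last term of
\eqref{eq:relative} to the left shows that $D(z_*)\in\Gk$. This contradicts
Lemma~\ref{lem:slopes}.
\end{proof}

Fix such $t_0$ and $\kappa$.

\begin{proposition}[Trapping]\label{prop:trap}
There is $\eta_0>0$ such that, for each sufficiently large $t_1$, the
following holds for all sufficiently negative $c$. Suppose that
$X\supset\{t\le t_1\}$, that $h\in C^{3,\alpha}(X)$, and that
$\hat u\in C^2(X)$ equals $z_*t+c$ on $\{t\le t_1\}$. Suppose also that on
$X\cap\{t\ge t_1\}$,
\begin{align}
 |\nabla(\hat u-z_*t)|+|\nabla^2(\hat u-z_*t)|+e^{2k\hat u}&\le\eta_0,
 \label{eq:B1}\\
 |\N_h(\hat u)|&\le\eta_0e^{-\gamma t}.\label{eq:B2}
\end{align}
Then $\bar u=\hat u+\phi_+$ is a strict supersolution, and the solution $u$ of
Proposition~\ref{prop:dir} satisfies
\begin{equation}\label{eq:trap}
 \hat u+\phi_-\le u\le\hat u+\phi_+ .
\end{equation}
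The constants do not depend on $X$, $h$ or $\hat u$.
\end{proposition}

\begin{proof}
As $t\to\infty$, we have $\phi_\pm=\pm c_\pm e^{-\gamma t}+O(e^{-2\gamma t})$,
with derivatives, where $c_\pm>0$. Put $b_*=p+(n-2k)z_*\ge1$. By
\eqref{eq:Gprime}, the linearization of $\sigma_k(\A[\cdot])$ at $z_*t$ in the
model sends $\phi(t)$ to $-S(z_*)(\phi''+b_*\phi')$. Thus \eqref{eq:tube},
\eqref{eq:B1} and \eqref{eq:B2} give, for $t\ge t_1$,
\[
 \N_h(\hat u+\phi_\pm)
 =\big[\pm c_\pm S(z_*)\gamma(b_*-\gamma)+O(\eta_0+e^{-\gamma t})\big]
 e^{-\gamma t}.
\]
This has the sign $\pm$ if $\eta_0$ is small and $t_1$ is large. In the same
region $\A[\hat u+\phi_+]$ is close to $D(z_*)\in\Gamma_{k-1}^+$ and has
positive $\sigma_k$, so it lies in $\Gk$.

On the compact set $\{t\le t_1\}$ we use Lemma~\ref{lem:schw}. There
$\hat u+\phi_-$ is nowhere admissible, and $\hat u+\phi_+$ is a strict
supersolution once $c$ is sufficiently negative. So $\hat u+\phi_-$ is a
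subsolution on $X$, and Lemma~\ref{lem:comp} with $U=\bar u$ proves
\eqref{eq:trap}.
\end{proof}

\section{Linear theory}\label{sec:linear}

Fix a subcritical component, and let $u_0$ be the profile of
Lemma~\ref{lem:sub}. In the model space, the linearization of $\N_0$ at $u_0$
is $-S(z)L$, where
\begin{gather*}
 Lw=w_{tt}+Bw_t+\mu_1e^{-2t}\Delta_yw+\mu_2\Delta_\theta w+Vw,\\
 B=p+(n-2k)z+\frac{S'(z)z'}{S(z)},\qquad V=\frac{2ke^{2ku_0}}{S(z)} .
\end{gather*}
Here $\mu_1(t)$ and $\mu_2(t)$ are the tangential and spherical eigenvalues of
the Newton tensor, divided by the radial eigenvalue $S(z)$.

The closure of the range of $\A[u_0]$ is a compact subset of
$\Gk\cup\{D(z_*)\}$. By Lemma~\ref{lem:slopes}, $L$ is therefore uniformly
elliptic for $g_0$. Its coefficients have bounded derivatives. As
$t\to-\infty$, $B\to b_*\ge1$ and $V$ decays exponentially. As $t\to+\infty$,
$B\to p\ge1$ and $V$ has a positive limit. Put
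\[
 \vartheta=\min\{\tfrac12,2kz_*\},\qquad
 \omega(t)=(1+e^{-t})^{-\vartheta},\qquad
 \|w\|_j=\|w/\omega\|_{C^{j,\alpha}(g_0)} .
\]

\begin{proposition}[Right inverse in the model]\label{prop:model}
There is a linear operator $\mathcal R$ with $L\mathcal Rf=f$ and
$\|\mathcal Rf\|_4\le C\|f\|_2$.
\end{proposition}

\begin{proof}
We use the following standard fact twice. Let $P$ be an elliptic operator with
the same bounds as $L$, and suppose that $P\varphi\le-\omega$ for some
$\varphi\asymp\omega$. Then the solutions of the zero Dirichlet problems on an
exhaustion converge, by the maximum principle. With the Schauder estimates,
they define a bounded linear right inverse of $P$ in the above norms.

\emph{Step 1: nonconstant spherical harmonics.}
On harmonics of degree $l$, the operator $L$ reduces to an operator $L_l$ in
$(t,y)$. We have $e^{2u_0}g_0=e^{2(u_0+t)}(|dy|^2+|dx|^2)$. Differentiating
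the translates of this metric in $x$ shows that $L_1J=0$, where
$J=(1+z)e^t>0$.

Let $W>0$ satisfy $W'/W=B+2J'/J$, and put $f_0=\omega/J$. The logarithmic
derivative of $Wf_0$ has positive limits at both ends, and that of $f_0$ has
negative limits. Hence
\[
 \varphi(t)=J(t)\int_t^\infty\frac1{W(s)}\int_{-\infty}^sWf_0\;ds
\]
is comparable to $\omega$. It satisfies $L_l\varphi\le L_1\varphi=-\omega$ for
$l\ge1$. So each $L_l$ with $l\ge1$ has a bounded right inverse.

\emph{Step 2: low frequencies of the radial mode.}
Fix $N\ge1$. Let $\mathcal E_s$ be the Banach space of bounded continuous
functions on $\R^p$ whose Fourier transforms are supported in the closed ball
of radius $Ne^s$. By Bernstein's inequality, $\Delta_y$ acts on $\mathcal E_s$
with norm at most $pN^2e^{2s}$.

Let $f(t,y)$ satisfy $\|f\|_2\le1$ and $f(s,\cdot)\in\mathcal E_s$ for every
$s$. For $t\ge s$, solve the ordinary differential equation in $\mathcal E_s$
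\[
 U_s''+BU_s'+VU_s=-\mu_1e^{-2t}\Delta_yU_s,\qquad
 U_s(s)=0,\quad U_s'(s)=f(s,\cdot).
\]
Write $t^+=\max\{t,0\}$. The behavior of $B$ and $V$ at the two ends shows
that the propagator of the scalar equation $U''+BU'+VU=0$ is bounded by
$Ce^{-\gamma_0(t^+-s^+)}$, for some $\gamma_0>0$ and all $t\ge s$. The
operator on the right-hand side has norm at most $CN^2e^{-2(t-s)}$, which is
integrable in $t$ uniformly in $s$. Gronwall's inequality gives
\[
 \|U_s(t)\|_\infty+\|U_s'(t)\|_\infty
 \le C_Ne^{-\gamma_0(t^+-s^+)}\omega(s).
\]
Therefore $w(t,\cdot)=\int_{-\infty}^tU_s(t)\,ds$ solves $Lw=f$ and satisfies
$|w|\le C_N\omega$. The Schauder estimates give $\|w\|_4\le C_N$.

\emph{Step 3: general sources.}
Fix $\Lambda$ so large that $(L-\Lambda)\omega\le-\omega$. Given $f$, we then
have $w_1$, linear in $f$, with
\[
 Lw_1=f+\Lambda w_1,\qquad \|w_1\|_4\le C\|f\|_2 .
\]
Let $\psi$ be a Schwartz function on $\R^p$ with integral one and with Fourier
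transform supported in the unit ball. Let $\varpi\ge0$ be a polynomial on
$SO(q+1)$ with integral one. Define
\[
 \mathcal Pw(t,y,\theta)=\iint\psi(\zeta)\varpi(O)\,
 w\big(t,y+N^{-1}e^{-t}\zeta,O\theta\big)\,d\zeta\,dO .
\]
Then $\mathcal Pw$ contains only finitely many spherical harmonics, and its
slice at $t=s$ lies in $\mathcal E_s$.

Rotations are isometries of $g_0$. The maps
$(t,y)\mapsto(t,y+e^{-t}\zeta)$ are generated by the unit fields
$e^{-t}\partial_{y_i}$, and they act on our spaces with norms at most
polynomial in $|\zeta|$. The fundamental theorem of calculus therefore gives
\[
 \|\mathcal Pw-w\|_2
 \le C\Big(N^{-1}+\int\varpi(O)|O-I|\,dO\Big)\|w\|_4 .
\]
Choose $N$ large and $\varpi$ concentrated near $I$, so that
$\Lambda\|w_1-\mathcal Pw_1\|_2\le\frac12\|f\|_2$.

Steps 1 and 2 provide $w_2$, linear in $f$, with
$Lw_2=-\Lambda\mathcal Pw_1$ and $\|w_2\|_4\le C\|f\|_2$. Thus
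$\|L(w_1+w_2)-f\|_2\le\frac12\|f\|_2$, and a Neumann series gives
$\mathcal R$.
\end{proof}

For large $T$, put $u_T=u_0(t-T)$ on the tube $\{t\ge T/2\}$ around the chosen
component. Let $\mathcal L_T$ be the linearization of $\N_0$ at $u_T$. On this
tube, $\|\cdot\|_j$ denotes the norm defined by $\bar g$ and the weight
$\omega(t-T)$.

\begin{lemma}[Right inverse on the tube]\label{lem:tubeinv}
For large $T$, the operator $\mathcal L_T$ has a linear right inverse
$\mathcal R_T$ with $\|\mathcal R_Tf\|_4\le C\|f\|_2$, where $C$ is
independent of $T$.
\end{lemma}

\begin{proof}
Cover the component by balls of radius $e^{-T/4}$ whose doubles have bounded
overlap. Let $\chi_i$ be a subordinate partition of unity. Let $\tilde\chi_i$
be cutoffs that equal one on $\operatorname{supp}\chi_i$ and are supported in
the doubles. Take all of them with the natural derivative bounds, and extend
them constantly along the normal fibers.

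Use Fermi coordinates centered in each ball. Dilation is an isometry of $g_0$,
and we use it to replace $t-T$ by $t$. Extend sources across $t=T/2$ by a
fixed extension operator, and set
\[
 \widetilde{\mathcal R}f=-\sum_i\tilde\chi_i\,\mathcal R\big(\chi_if/S\big).
\]
By \eqref{eq:fermi}, the coefficients of $\mathcal L_T$ and $-SL$ differ by
$O(e^{-T/4})$ on these charts. Since $r\le e^{-T/2}$, the $\bar g$-derivatives
of the cutoffs are $O(e^{-T/4})$ as well. Hence
$\|\mathcal L_T\widetilde{\mathcal R}f-f\|_2\le Ce^{-T/4}\|f\|_2$, and a
Neumann series completes the proof.
\end{proof}

\section{Nonlinear matching and completion}\label{sec:match}

Choose $\delta$ in \eqref{eq:delta} so that also $\gamma<\vartheta$ on every
subcritical component. Take $\eta_0$ and $t_1$ from
Proposition~\ref{prop:trap}. Increase $t_1$ so that the errors $O(e^{-t})$
arising below from \eqref{eq:tube} are at most $\frac12\eta_0e^{-\gamma t}$
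for $t\ge t_1$. Three more parameters are chosen in this order: $R$ large,
$\eta$ small, and $c$ very negative.

Define $T$ by $z_*T=-c$ on a subcritical component, and by $u_0(T)=c$ on a
critical one. Thus $T\to\infty$ as $c\to-\infty$. Around the subcritical
components, consider the slabs
\[
 Z=\{T-R-3\le t\le T-R-2\},\qquad Z'=\{T-R-4\le t\le T-R-1\},
\]
and let
\[
 \mathcal K=\{h\in C^{3,\alpha}(M\setminus\Sigma):\
 h=0\text{ outside }Z,\ \|h\|_{C^{3,\alpha}}\le\eta\}.
\]
This set is convex and compact in the $C^{2,\alpha}$ topology. If there is no
subcritical component, then $\mathcal K=\{0\}$.

\begin{lemma}[Inner solution]\label{lem:inner}
Fix $R$, and let $\eta$ be small and $T$ large. On the tube $\{t\ge T/2\}$
around a subcritical component, every $h\in\mathcal K$ determines a solution
$\uin=u_T+w$ of $\N_h(\uin)=0$ with
\[
 \|w\|_4\le Ce^{-T/4}+C_R\eta .
\]
The map $h\mapsto w$ is continuous from $C^{2,\alpha}$ to the norm
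$\|\cdot\|_4$.
\end{lemma}

\begin{proof}
By \eqref{eq:fermi}, $\N_0(u_T)=O(e^{-t})$ with derivatives. Since
$\vartheta\le1/2$ and $t\ge T/2$, this gives
$\|\N_h(u_T)\|_2\le Ce^{-T/4}+C_R\eta$. Put
$\mathcal Q_h(w)=\N_h(u_T+w)-\mathcal L_Tw$. Because $\omega\le1$, we have on
the unit ball
\[
 \|\mathcal Q_h(w)-\mathcal Q_h(w')\|_2
 \le C(\|w\|_4+\|w'\|_4+\eta)\|w-w'\|_4 .
\]
The contraction principle solves $w=-\mathcal R_T\mathcal Q_h(w)$, with the
stated bound and with continuous dependence on $h$.

The matrices $\A[u_0]$ stay in a compact subset of $\Gamma_{k-1}^+$, so
$\A[\uin]\in\Gamma_{k-1}^+$. The equation gives $\sigma_k(\A[\uin])>0$. Hence
$\uin$ is admissible.
\end{proof}

Let $t_2>t_1+1$ be arbitrary. Obtain $X$ from $M$ by removing the tubes
$\{t>T-R\}$ around the subcritical components and the tubes $\{t>t_2\}$ around
the critical ones. Let $\chi_0$ be a cutoff on $\R$ that vanishes on
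$(-\infty,0]$ and equals one on $[1,\infty)$. For $h\in\mathcal K$, define
$\hat u=c$ outside the tubes, and
\[
 \hat u=
 \begin{cases}
 z_*t+c+\chi_0(t-T/2)\,(\uin-z_*t-c)&\text{near a subcritical component},\\
 c+\chi_0(t-t_1)\,(u_0(t+T)-c)&\text{near a critical component}.
 \end{cases}
\]

\begin{lemma}[Outer solution]\label{lem:outer}
The parameters $R,\eta,c$ can be chosen independently of $t_2$ so that
Proposition~\ref{prop:trap} applies to $\hat u$ for every $h\in\mathcal K$.
For these $R$ and $\eta$, the resulting solution $\uout$ satisfies
\begin{equation}\label{eq:close}
 \|\uout-\uin\|_{C^{5,\alpha}(Z)}\longrightarrow0\qquad\text{as }c\to-\infty,
\end{equation}
uniformly in $h$ and $t_2$.
\end{lemma}

\begin{proof}
Near a subcritical component, Lemmas~\ref{lem:sub} and~\ref{lem:inner} bound
the left side of \eqref{eq:B1} by $C(e^{-2kz_*R}+\|w\|_4)$. This is at most
$\eta_0$ with our order of choices. For $t\ge T/2+1$ we have $\N_h(\hat u)=0$.
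For $t_1\le t\le T/2+1$, formula \eqref{eq:tube} and $G(z_*)=0$ give
\[
 |\N_h(\hat u)|\le\tfrac12\eta_0e^{-\gamma t}+Ce^{-\vartheta T/2}.
\]
Since $\gamma<\vartheta$, this implies \eqref{eq:B2} for large $T$.

Near a critical component, Lemma~\ref{lem:crit} shows that the left side of
\eqref{eq:B1} is $O(1/T)$. The residual is the error $O(e^{-t})$ from
\eqref{eq:tube}, plus a term $O(1/T)$ supported in $\{t_1\le t\le t_1+1\}$. So
both conditions hold for large $T$.

By \eqref{eq:trap}, $|\uout-\uin|\le C_Re^{-\gamma T}$ on $Z'$. There both
functions are bounded independently of $T$, and the geometry is bounded by
\eqref{eq:fermi}. Hence (L) bounds them in $C^{5,\alpha}$ on a slab between
$Z$ and $Z'$. By interpolation, their difference tends to zero in $C^2$ on
that slab. It therefore solves a homogeneous, uniformly elliptic linear
equation with bounded $C^{3,\alpha}$ coefficients. The Schauder estimate gives
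\eqref{eq:close}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
For $h\in\mathcal K$, glue the two solutions across $Z$. Near each subcritical
component put
\[
 u_h=\uout+\chi_0(t-T+R+3)\,(\uin-\uout),
\]
which means $u_h=\uin$ for $t\ge T-R-2$. Put $u_h=\uout$ on the rest of $X$.
On $Z$, the matrices $\A[\uin]$ lie in a compact subset of $\Gk$ that is
independent of $T$. So $u_h$ is admissible by \eqref{eq:close}. Define
\[
 \Phi(h)=1+h-e^{-2ku_h}\sigma_k(\A[u_h]).
\]
This function vanishes outside $Z$. By \eqref{eq:close}, its $C^{3,\alpha}$
norm is at most $\eta$ when $c$ is sufficiently negative. Fix such a $c$. Then
$\Phi$ maps $\mathcal K$ to itself.

The map $\Phi$ is continuous in $C^{2,\alpha}$, by Lemma~\ref{lem:inner},
Proposition~\ref{prop:dir} and the uniform $C^{5,\alpha}$ bounds. Schauder's
theorem gives a fixed point $h=\Phi(h)$, and for it $\N_0(u_h)=0$.

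If there is no critical component, $u=u_h$ is already defined on
$M\setminus\Sigma$. Otherwise let $t_2\to\infty$. By \eqref{eq:trap} and
Lemma~\ref{lem:inner}, the solutions are locally bounded above, and they are
locally bounded below where $t>t_0$. Since $M\setminus\Sigma$ is connected,
(L) gives local two-sided bounds and a subsequence converging to a solution
$u$ on $M\setminus\Sigma$. In both cases $u$ is smooth by elliptic regularity.

Put $\tilde g=e^{2u}\bar g$. Near a subcritical component $u$ is bounded,
which gives (ii). Near a critical component $u=u_0(t+T)+O(1)$, so
$e^{2u}\asymp t^{-1/k}$, which gives (iii). Finally, $|dt|_{\bar g}=1$ near
$\Sigma$ and $\int^\infty t^{-1/(2k)}dt=\infty$. Hence every curve approaching
$\Sigma$ has infinite length, and $\tilde g$ is complete.
\end{proof}

\section{Schwarzschild necks and nonsmooth singular sets}\label{sec:necks}

Put $\nu=(n-2k)/k$. In stereographic coordinates $x$ on $\Sp^n$, let
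$t=-\log|x|$ and $g_{\rm cyl}=dt^2+g_{\Sp^{n-1}}$. Consider a metric
$e^{2u(t)}g_{\rm cyl}$ with slope $z=\tanh(\ell/2)$, where $\ell=\ell(t)$.
Then $z'=a\ell'$, so the model form of \eqref{eq:tube} with $p=0$ gives the
eigenvalues
\[
 a\,\big(-1-\ell',1^{[n-1]}\big),\qquad a>0.
\]
The vector $(s,1^{[n-1]})$ lies in $\Gk$ exactly when $s>-(n-k)/k$. Thus the
metric is admissible if and only if
\begin{equation}\label{eq:ell}
 \ell'<\nu .
\end{equation}
The round metric has $u=-\log\cosh t$ and $\ell=-2t$. The Schwarzschild
metrics, for which $\sigma_k=0$, have $\ell'=\nu$.

\begin{lemma}[Bubble--Schwarzschild transition]\label{lem:neck}
Let $0<\beta<\nu$, $0<\rho<1$ and $0<\epsilon\le(\rho/e)^{1+2/\beta}$. There
is an admissible conformal metric on $\{|x|\ge\epsilon\}\subset\Sp^n$ that is
round on $\{|x|\ge\rho\}$ and extends smoothly by inversion in
$\{|x|=\epsilon\}$.
\end{lemma}

\begin{proof}
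Put $t_\rho=-\log\rho$ and $t_*=-\log\epsilon$. Let $\chi$ be a nondecreasing
cutoff that vanishes for $t\le t_\rho$ and equals one for $t\ge t_\rho+1$. Set
\[
 \ell=-2t+\chi\cdot\big((\beta+2)t-\beta t_*\big).
\]
By the hypothesis on $\epsilon$, the last factor is nonpositive for
$t\le t_\rho+1$. Hence $\ell'\le\beta$, and \eqref{eq:ell} holds. Define $u$
by $u'=\tanh(\ell/2)$, with $u=-\log\cosh t$ for $t\le t_\rho$. Near $t_*$ we
have $\ell=\beta(t-t_*)$, so $u$ is even about $t_*$.
\end{proof}

For small $\rho$, choose $m\ge c_n\rho^{-n}$ points of $\Sp^n$, with $m\ge3$,
such that the closed caps $B_i(\rho)$ are disjoint. Here
$B_i(\rho)=\{|x|\le\rho\}$ in the stereographic coordinate centered at the
$i$-th point. For $0<\epsilon\le\rho/e$, let $\iota_i$ be the inversion in
$\partial B_i(\epsilon)$. The words of even length in these inversions form a
Schottky group. Denote its limit set by $\Lambda_\epsilon$.

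\begin{lemma}[Dimension of the limit set]\label{lem:dim}
For fixed $\rho$ and fixed centers, $\dim_H\Lambda_\epsilon$ is continuous in
$\epsilon\in(0,\rho/e]$, and
\begin{equation}\label{eq:dim}
 \frac{\log(m-1)}{\log(\epsilon^{-2})}\le\dim_H\Lambda_\epsilon
 \le\frac{\log(m-1)}{\log(\rho^2/(2\epsilon^2))}.
\end{equation}
\end{lemma}

\begin{proof}
The spherical derivative of $\iota_i$ is
$|\iota_i'|=\epsilon^2(1+|x|^2)/(|x|^2+\epsilon^4)$. Outside $B_i(\rho)$ it
lies in $[\epsilon^2,2\epsilon^2/\rho^2]\subset(0,1)$.

The points of $\Lambda_\epsilon$ are coded by the infinite words
$I=i_1i_2\cdots$ with $i_s\ne i_{s+1}$. Write $I_s=i_{s+1}i_{s+2}\cdots$. The
coding map satisfies $\pi(I)=\iota_{i_1}\pi(I_1)\in B_{i_1}(\epsilon)$.
Suppose that $I$ and $I'$ first differ in position $j+1$. The distortion
identity for M\"obius maps gives, for the chordal distance,
\begin{equation}\label{eq:mob}
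 |\pi(I)-\pi(I')|=|\pi(I_j)-\pi(I_j')|
 \prod_{s=1}^j\Big(|\iota_{i_s}'|(\pi(I_s))\,
 |\iota_{i_s}'|(\pi(I_s'))\Big)^{1/2}.
\end{equation}
The first factor lies between a constant $c_\rho>0$ and $2$. So the distance
lies between $c_\rho\epsilon^{2j}$ and $2(2\epsilon^2/\rho^2)^j$.

There are $m(m-1)^{j-1}$ words of length $j$. Covering by the corresponding
cylinders gives the upper bound in \eqref{eq:dim}. Now give all cylinders of
the same length equal mass. A set of diameter less than $c_\rho\epsilon^{2j}$
then has mass at most $(m-1)^{-j}$. The mass distribution principle gives the
lower bound.

The cylinders shrink uniformly, so $\pi(I)$ depends continuously on
$\epsilon$, uniformly in $I$. For two nearby values of $\epsilon$, the
logarithms of corresponding factors in the product \eqref{eq:mob} therefore
have ratio uniformly close to one. The two limit sets are thus bi-H\"older
equivalent with exponents close to one. This proves continuity.
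\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fractal}]
Take $\epsilon_\rho=(\rho/e)^{1+2/\beta}$. By \eqref{eq:dim},
\[
 \liminf_{\rho\to0}\dim_H\Lambda_{\epsilon_\rho}\ge\frac{n\beta}{2(\beta+2)} .
\]
As $\beta\uparrow\nu$, the right side tends to $(n-2k)/2$. Fix $\beta$ and
$\rho$ with $\dim_H\Lambda_{\epsilon_\rho}>d$. By Lemma~\ref{lem:dim}, the
dimension is continuous in $\epsilon$ and tends to zero with $\epsilon$. So
$\dim_H\Lambda_\epsilon=d$ for some $\epsilon<\epsilon_\rho$.

Remove the interiors of the caps $B_i(\epsilon)$ from the round sphere, and
apply Lemma~\ref{lem:neck} in each $B_i(\rho)$. The double of the resulting
manifold is closed, connected, locally conformally flat and admissible. It is
the quotient of $\Sp^n\setminus\Lambda_\epsilon$ by the Schottky group.

By the theorem of Guan--Wang \cite{GW} and Li--Li \cite{LL}, every closed,
connected, locally conformally flat admissible manifold has a conformal metric
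solving \eqref{eq:main}. The lift of this metric to
$\Sp^n\setminus\Lambda_\epsilon$ is complete and conformal to the round
metric.
\end{proof}

\appendix
\section{Algebraic formulas for the model}\label{app}

We first prove \eqref{eq:Gprime}. Let $\alpha_j$ and $\beta_j$ be the values
of $\sigma_j$ on the vector $((-b)^{[p]},a^{[q]})$ with one entry $a$,
respectively one entry $-b$, deleted. Then
\[
 S=\alpha_{k-1}+a\alpha_{k-2}=\beta_{k-1}-b\beta_{k-2},\qquad
 q\alpha_{k-1}+p\beta_{k-1}=(n-k)S .
\]
The radial, tangential and spherical Newton eigenvalues of $D(z)$ are $S$,
$\beta_{k-1}-a\beta_{k-2}$ and $2\alpha_{k-1}-S$. Since $da/dz=-z$ and
$db/dz=1+z$,
\[
 G'=zS-p(1+z)(\beta_{k-1}-a\beta_{k-2})-qz(2\alpha_{k-1}-S).
\]
Eliminating $\alpha_{k-1}$ and using $(1+z)a=(1-z)b$, we obtain
\[
 G'=-(n-2k+p)zS-p(1-z)(\beta_{k-1}-b\beta_{k-2})
   =-\big(p+(n-2k)z\big)S .
\]

Finally, we compare the two thresholds. Let $P_j(d)$ be $j!$ times the
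coefficient of $s^j$ in $(1+s)^{(n+d)/2}(1-s)^{(n-d)/2}$. Differentiation in
$s$ gives
\[
 P_{j+1}=dP_j-j(n-j+1)P_{j-1}.
\]
So $d_{k,n}$ is the largest eigenvalue of the symmetric tridiagonal
$k\times k$ matrix with zero diagonal and off-diagonal entries
$\sqrt{j(n-j+1)}$, $1\le j<k$. By the Perron--Frobenius theorem, it is
strictly increasing in $n$ when $k\ge2$. For $n=2k$, the number $d=2k-2$ is a
zero of $P_k$, because $\binom{2k-1}k=\binom{2k-1}{k-1}$. Hence
$d_{k,n}>2k-2$ for $n>2k$, that is, $p_k(n)<(n-2k)/2$.

\end{document}
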